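\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Om}{\overline{\Omega}}

\begin{document}
\title[Uniqueness with finitely many point sources]{Uniqueness for Coefficient Inverse Problems for the Wave Equation with Finitely Many Point Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35R30; Secondary 35L05}
\keywords{coefficient inverse problem, wave equation, point sources, formally determined data, Carleman estimate}

\begin{abstract}
Coefficient inverse problems for the wave equation in $\R^n$, $n\ge2$, are studied in the case of zero initial conditions and finitely many point sources. It is proven that boundary data determine the speed of sound if the sources surround the domain and the travel time metric admits a strictly convex function. The number of sources can be as small as $n+1$. Similar theorems are proven for a potential and for a Riemannian metric. The proofs rest on a Carleman estimate for several waves at once, in which the indefinite terms on the wave fronts cancel.
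\end{abstract}

\maketitle

\section{Introduction}

The wave equation with a variable speed is the standard model in seismic exploration, medical ultrasound and nondestructive testing. In these applications the medium is at rest until a source is fired, and the number of sources is finite. Whether the resulting boundary data determine the speed is a long-standing question.

We answer it affirmatively in $\R^n$, $n\ge2$, for point sources which surround the domain of interest and for a speed whose travel time metric admits a strictly convex function. The observation time is finite, no smallness is assumed, and $n+1$ sources can be enough. The geometric conditions concern only one of the two media being compared. We also prove uniqueness for a potential and, with more sources, for a Riemannian metric up to an isometry. We are not aware of an earlier theorem of this kind for a speed or a metric.

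Each of our Coefficient Inverse Problems (CIPs) is formally determined: the data consist of finitely many functions of $n$ variables, and so does the unknown. By contrast, the boundary control method \cite{BK,KKL} uses all boundary sources. Rigidity theorems for travel times, such as \cite{SUV} for $n\ge3$ and the recent work \cite{St} for $n=2$, use a continuum of sources. The single measurement of \cite{HLO} encodes infinitely many point sources.

The main tool for formally determined CIPs is the method of Bukhgeim and Klibanov \cite{BuK}, see also \cite{BY,SU}. It requires an initial condition which does not vanish anywhere in the domain, and this excludes exterior sources. For waves coming from outside, uniqueness was obtained for coefficients close to constants, see \cite{Rom,MPS}. Rakesh and Salo \cite{RS1,RS2} removed the smallness condition for a potential. They used two waves of which one, after time reversal, continues the other across its front, for example two opposite plane waves. In a variable background this matching is lost, unless there is a symmetry \cite{MS}. Oksanen, Rakesh and Salo showed that finitely many plane waves distinguish the Euclidean metric from all others \cite{ORS1}. The closest result to ours is their paper \cite{ORS2}. It determines variable principal coefficients under convexity, no-caustics and spanning conditions, but every plane wave has to be accompanied by a ``complementary solution'' which continues it across the front. We need no such solutions.

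We use a Carleman weight, as Klibanov, Li, Nguyen and Yang \cite{KLNY} did to convexify a CIP for the transport equation with point sources. In their scheme the problem is first transformed using the fact that the coefficient does not depend on the position of the source. Next, a Carleman Weight Function (CWF), which is monotone along the rays, absorbs the remaining linear and nonlinear terms. The first step of \cite{KLNY} is a differentiation with respect to the source position. We have finitely many sources, and we take a weighted sum over them.

This sum works for the following reason. The Carleman estimate for one wave contains an indefinite integral over the front. This integral is linear in the direction of the ray. We apply the transport operator to the difference of two waves twice. The trace of the result on the front is then, to leading order, the same function for all sources. Hence the indefinite integrals cancel as soon as a positive combination of the ray directions vanishes. A small tilt of the CWF in time leaves a positive remainder.

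The idea of cancelling front terms between two waves belongs to \cite{RS1,RS2}. Straightening of the front was used in \cite{Rom,KLZ}, layer stripping with convex surfaces in \cite{SU,SUV}, and Green's functions as coordinates in \cite{LTU}.

Below all functions are real valued, ``smooth'' means $C^\infty$, and repeated indices $k,l$ are summed. Section 2 states the forward and inverse problems. Section 3 contains the transformation. Five theorems are formulated in section 4 and proven in section 5.

\section{Statements of Forward and Inverse Problems}

Let $\Omega\subset\R^n$ be a bounded domain with a smooth boundary, and let $y_1,\dots,y_N\in\R^n\setminus\Om$. Consider the operator
\begin{equation}
\A=g^{kl}(x)\partial_k\partial_l+b^k(x)\partial_k-q(x). \tag{2.1}
\end{equation}
Its coefficients are smooth, $(g^{kl})$ is the inverse of a Riemannian metric $g$, and $\A=\Delta$ outside of a ball. Lengths, geodesics, gradients $\nabla$ and Hessians $\nabla^2$ refer to $g$. Let $\tau_j(x)$ be the distance from $y_j$ to $x$.

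\medskip
\textbf{Forward Problem.} \emph{For $j=1,\dots,N$ find the distribution $E_j$ such that}
\begin{equation}
(\partial_t^2-\A)E_j=\delta(x-y_j)\delta(t),\qquad E_j=0\ \text{ for }t<0. \tag{2.2}
\end{equation}

By elliptic regularity, the convolution of $E_j$ in $t$ with a test function is smooth for $x\ne y_j$. Hence the trace of $E_j$ on $\partial\Omega\times\R$ is well defined.

\medskip
\textbf{Coefficient Inverse Problems.} \emph{Let $\A$ be known outside of $\Omega$, and let the traces}
\begin{equation}
E_j|_{\partial\Omega\times(-\infty,T)},\qquad j=1,\dots,N, \tag{2.3}
\end{equation}
\emph{be given.}

\textbf{CIP 1.} \emph{For $\A=c^2(x)\Delta$, determine the speed $c>0$.}

\textbf{CIP 2.} \emph{For $\A=c^2(x)\Delta-q(x)$ with a known $c$, determine $q$.}

\textbf{CIP 3.} \emph{For the Laplace--Beltrami operator $\A=\Delta_g$, determine $g$ up to a diffeomorphism which is the identity outside of $\Omega$.}

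\medskip
A tilde always marks the objects of a second operator $\tilde\A$ of the same type, with $\tilde\A=\A$ outside of $\Omega$. For $x\in\Om$ let $J(x)$ be the set of those $j$ for which $x$ is not a cut point of $y_j$. If $j\in J(x)$, then $\tau_j$ is smooth near $x$, and $L_j=\nabla\tau_j$ is the unit direction of the ray. The following conditions involve $g$, but not $\tilde g$.

\begin{itemize}
\item[(G1)] There is a smooth function $F$ near $\Om$ with $\nabla^2F>0$.
\item[(G2)] For every $x\in\Om$, the origin is an interior point of the convex hull of $\{L_j(x):j\in J(x)\}$.
\item[(G3)] $F=0$ on $\partial\Omega$, and for every $x\in\Om$ the set $\{L_j(x):j\in J(x)\}$ is $\delta_n$-dense in the unit sphere at $x$.
\end{itemize}

The number $\delta_n>0$ depends only on $n$ and is chosen as follows. Take unit vectors $\xi_i\in\R^n$ with nonzero last components such that the tensors $\xi_i^{\otimes5}$ span the space $\mathrm{Sym}^5$ of symmetric 5-tensors. Then $0$ is interior to the convex hull of the tensors $(\pm\xi_i)^{\otimes5}$. Let $\delta_n$ be so small that this property, and the nonvanishing of the last components, survive when each vector $\pm\xi_i$ is moved by at most $\delta_n$.

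By (G1), the lengths of geodesic segments in $\Om$ have a finite supremum $\ell$. We will need two lemmas which collect known facts. The index $j$ is omitted in them.

\medskip
\textbf{Lemma 2.1.} \emph{1. $E=0$ for $t<\tau(x)$. If $\gamma$ is a unit speed geodesic with $\gamma(0)=y$ and $t>0$, then the covector $dt-\dot\gamma(t)^\flat$ at $(\gamma(t),t)$ belongs to the wave front set $WF(E)$.}

\emph{2. Let $x_0\neq y$ not be a cut point of $y$. Then near $(x_0,\tau(x_0))$ the set $WF(E)$ is conormal to $\{t=\tau(x)\}$, and the convolution $u=E*t_+^{(n-3)/2}$ in $t$ has the form}
\begin{equation}
u(x,t)=V(x,t-\tau(x))\,\mathbf 1_{\{t\ge\tau(x)\}}. \tag{2.4}
\end{equation}
\emph{Here $V(x,s)$ is smooth up to $s=0$, and $V(x,0)$ is nonzero and independent of $q$.}

\textbf{Proof.} The first claim is the finite speed of propagation. Let $\chi_+^a(s)=s_+^a/\Gamma(a+1)$. Hadamard's construction \cite[section 17.4]{H} expands $E$ in the terms $\alpha_i(x)\chi_+^{i-(n-1)/2}(t-\tau(x))$, $i\ge0$. The function $\alpha_0$ is nonzero and independent of $q$. The remainders vanish for $t<\tau$ and become arbitrarily smooth.

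The construction is valid near $(x_0,\tau(x_0))$. Indeed, the past of a small neighborhood of this point meets $\{t\ge\tau(x)\}$ only over a thin neighborhood of the unique minimizing geodesic from $y$ to $x_0$, and that neighborhood avoids the cut locus. Since $\chi_+^a*\chi_+^{a'}=\chi_+^{a+a'+1}$, part 2 follows. The expansion near $y$ and the propagation of singularities \cite[Theorem 26.1.1]{H} give the rest of part 1. $\square$

\medskip
\textbf{Lemma 2.2.} \emph{1. Let $D_0\subset D\subset\R^n$ be open sets. Let a distribution $w$ solve $(\partial_t^2-\A)w=0$ in $D\times(-\infty,T)$ and vanish in $D_0\times(-\infty,T)$. Then $w=0$ near $(x,t)$ if $x$ can be joined to $D_0$ by a path in $D$ of length less than $T-t$.}

\emph{2. If $\A$ and $\tilde\A$ have the same data (2.3), then $E=\tilde E$ in $(\R^n\setminus\Om)\times(-\infty,T)$.}

\textbf{Proof.} After a mollification in $t$ we may assume that $w$ and $E-\tilde E$ are smooth. Part 1 is then Tataru's theorem \cite{T}, see also \cite[Chapter 3]{KKL}. Part 2 follows from the energy estimate in $\R^n\setminus\Om$, since the sources cancel in $E-\tilde E$. $\square$

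\section{Transformation}

In this section we work with one wave, near a point $p$ at which (2.4) holds.

\subsection{The equation behind the front}

Let $s=t-\tau(x)$, and define
\begin{equation}
L=g^{kl}\tau_k\partial_l,\qquad M=L+\tfrac12\big(g^{kl}\tau_{kl}+b^k\tau_k\big),\qquad P=\A-2M\partial_s, \tag{3.1}
\end{equation}
where subscripts of $\tau$ denote derivatives. Substituting (2.4) in $(\partial_t^2-\A)u=0$, we obtain
\begin{equation}
g^{kl}\tau_k\tau_l=1,\qquad PV=0\ \text{ for }s\ge0,\qquad MV(\cdot,0)=0. \tag{3.2}
\end{equation}
For CIP 1 the last two equations, divided by $c^2$, do not contain $c$. Note that $[P,M]=[\A,M]$ is a second order operator in $x$ only.

\subsection{The case of unknown principal coefficients}

Let $b^k=\tilde b^k$ and $q=\tilde q=0$. Denote
\[
H=(g^{kl}-\tilde g^{kl}),\qquad h=\A H,\qquad \theta=\tau-\tilde\tau,\qquad W=V-\tilde V,\qquad Y=MW,
\]
where $\A$ acts on each entry of $H$. The symbol $O_i$ stands for any linear differential operator in $x$ of order at most $i$ whose coefficients are smooth in $(x,s)$. These coefficients may depend on both media and both waves. Put
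\[
R=2(M-\tilde M)\tilde V=\tilde V\A\theta+O_1\theta+O_0H .
\]
Subtracting equations (3.2) for the two media, we obtain
\begin{equation}
PW=R_s+O_0H,\qquad Y(\cdot,0)=-\tfrac12R(\cdot,0), \tag{3.3}
\end{equation}
\begin{equation}
L'\theta=-\tfrac12H(d\tau,d\tau),\qquad L'=\tfrac12\tilde g^{kl}(\tau_k+\tilde\tau_k)\partial_l . \tag{3.4}
\end{equation}
We have $L-L'=(H^{kl}\tau_k+\frac12\tilde g^{kl}\theta_k)\partial_l$. Regarding the functions $\partial_l\A\theta$ as coefficients, we see that $(L-L')\A\theta=O_0H+O_1\theta$. Hence, by (3.4),
\[
L\A\theta=\A L'\theta+[L',\A]\theta+(L-L')\A\theta=-\tfrac12h(d\tau,d\tau)+O_1H+O_2\theta .
\]
Therefore
\begin{equation}
MR=-\tfrac12\tilde V\,h(d\tau,d\tau)+O_1H+O_2\theta. \tag{3.5}
\end{equation}
Next, $MPY=M^2PW+M[\A,M]W$, and $M[\A,M]W=O_2Y+O_2W$. Thus (3.3) and (3.5) imply
\begin{equation}
MPY=O_1h+O_2H+O_3\theta+O_2Y+O_2W, \tag{3.6}
\end{equation}
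\begin{equation}
MY(\cdot,0)=\tfrac14\tilde V(\cdot,0)\,h(d\tau,d\tau)+O_1H+O_2\theta. \tag{3.7}
\end{equation}
The function $h$ in (3.7) is the same for all sources.

\subsection{The case of an unknown potential}

Let $\A$ and $\tilde\A$ differ only in $q$. Let $\tau=\tilde\tau$, and let $W=V-\tilde V$ vanish at $s=0$. Denote $h=q-\tilde q$ and $Y=W_s$. Then $PW=h\tilde V$, and so
\begin{equation}
MPY=O_1h,\qquad MY(\cdot,0)=-\tfrac12\tilde V(\cdot,0)\,h. \tag{3.8}
\end{equation}

\subsection{The Carleman Weight Function}

Let $\nabla^2F(p)>0$ and $dF(p)\ne0$. Choose $\kappa>0$ with $\nabla^2F(p)\ge3\kappa g$. Choose $\beta\in(0,\kappa/8)$ so small that the function
\[
\psi(x)=F(x)-F(p)-\beta|x-p|^2
\]
satisfies $\nabla^2\psi(p)\ge2\kappa g$. For parameters $B\ge1$ and $\lambda\ge B^2$ our CWF is $e^{2\lambda\varphi}$, where
\begin{equation}
\varphi(x,s)=\psi(x)+\sigma s-\beta s^2,\qquad \sigma=B\lambda^{-1/2}. \tag{3.9}
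\end{equation}
Let $D_r=\{|x-p|<r\}$ and $Q_r=D_r\times[0,r)$. Functions in $C_0^\infty(Q_r)$ need not vanish at $s=0$. Introduce the norms
\[
|f|_i^2=\sum_{|\alpha|\le i}\lambda^{2(i-|\alpha|)}\int_{D_{2r}}|\partial_x^\alpha f|^2e^{2\lambda\psi}dx,\qquad
\|Y\|_i^2=\int_0^{2r}|Y(\cdot,s)|_i^2\,e^{2\lambda(\sigma s-\beta s^2)}ds .
\]
Constants $C,c_0>0$ may change from line to line, but \emph{they depend neither on $\lambda$ nor on $B$}. Constants $C_B$ may depend on $B$. The phrase ``for large $\lambda$'' means $\lambda\ge\lambda_0(B)$. Evaluating a Gaussian integral, we obtain for functions of $x$ alone
\begin{equation}
\|f\|_i^2\le C_B\lambda^{-1/2}|f|_i^2. \tag{3.10}
\end{equation}

\section{Carleman Estimate and Uniqueness Theorems}

\textbf{Lemma 4.1.} \emph{Let $X$ be the sum of a smooth vector field $X_0$ and a smooth function, and let $X_0F(p)\ne0$. If $r$ is small, then for large $\lambda$ and all $f\in C_0^\infty(D_{2r})$}
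\begin{equation}
\lambda|f|_i\le C|Xf|_i,\qquad 0\le i\le3, \tag{4.1}
\end{equation}
\begin{equation}
|f|_2\le C\big(|\A f|_0+\lambda|f|_1\big), \tag{4.2}
\end{equation}
\begin{equation}
\lambda|f|_2+|f|_3\le C\lambda^{1/2}|\A f|_1. \tag{4.3}
\end{equation}

Integration in $s$ gives the same estimates for the norms $\|\cdot\|_i$.

Let now $\tau_j$, $j\in J$, be finitely many smooth solutions of $|\nabla\tau_j|=1$ near $p$, and let $L_j,M_j,P_j$ be their operators (3.1). Let $\mathcal S$ be a finite dimensional Euclidean space, and let $a_j$ be smooth $\mathcal S$-valued functions. Assume that
\begin{equation}
L_jF(p)\neq0,\qquad j\in J. \tag{4.4}
\end{equation}
Assume also that there are smooth functions $\mu_j>0$ such that
\begin{equation}
\sum_j\mu_j\,(a_j\cdot z)^2L_j=0\ \text{ near }p,\qquad \forall z\in\mathcal S, \tag{4.5}
\end{equation}
and that
\begin{equation}
\sum_j\big(\xi\cdot L_j(p)\big)^2\big(a_j(p)\cdot z\big)^2>0,\qquad \forall\xi\in\R^n\setminus\{0\},\ z\in\mathcal S\setminus\{0\}. \tag{4.6}
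\end{equation}

\medskip
\textbf{Theorem 4.1} (Carleman estimate). \emph{Let (4.4)--(4.6) hold, and let $r$ be small. Then for every $B\ge1$, for large $\lambda$ and for all $Y_j\in C_0^\infty(Q_{2r})$, $h\in C_0^\infty(D_{2r};\mathcal S)$}
\begin{multline}
B\lambda^{1/2}|h|_1^2+\lambda\sum_j\|Y_j\|_2^2\\
\le C\sum_j\Big(\|M_jP_jY_j\|_0^2+B^{-1}\lambda^{3/2}\big|M_jY_j(\cdot,0)-a_j\cdot h\big|_1^2\Big). \tag{4.7}
\end{multline}

\medskip
\textbf{Theorem 4.2} (local uniqueness). \emph{Let $\A,\tilde\A$ be operators (2.1) near $p$ with $b^k=\tilde b^k$, and let $\nabla^2F(p)>0$. For $j\in J$ let $(\tau_j,V_j)$ and $(\tilde\tau_j,\tilde V_j)$ be smooth solutions of (3.2) near $(p,0)$ for $\A$ and $\tilde\A$ respectively, with $\tilde V_j(p,0)\ne0$. Assume (4.4), and assume that $\A=\tilde\A$, $\tau_j=\tilde\tau_j$, $V_j=\tilde V_j$ wherever $F(x)>F(p)$. Then $\A=\tilde\A$ near $p$ in each of the following cases.}
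\begin{itemize}
\item[(a)] \emph{$q=\tilde q=0$, the matrix $H$ is scalar at each point, and $0$ is interior to the convex hull of the vectors $L_j(p)$.}
\item[(b)] \emph{$g=\tilde g$, $\tau_j=\tilde\tau_j$, $V_j(\cdot,0)=\tilde V_j(\cdot,0)$, and $0$ is interior to the convex hull of the vectors $L_j(p)$.}
\item[(c)] \emph{$q=\tilde q=0$, and $0$ is interior in $\mathrm{Sym}^5$ to the convex hull of the tensors $d\tau_j(p)^{\otimes5}$.}
\end{itemize}

\medskip
\textbf{Theorem 4.3} (the main result). \emph{Let the metric $g=c^{-2}dx^2$ satisfy (G1) and (G2), and let}
\begin{equation}
T>\ell+\max_j\max_{\Om}\tau_j. \tag{4.8}
\end{equation}
\emph{Let $\tilde c$ be any smooth positive speed which equals $c$ outside of $\Omega$ and produces the same data (2.3) in CIP 1. Then $\tilde c=c$.}

\medskip
\textbf{Theorem 4.4.} \emph{Under conditions (G1), (G2) and (4.8), CIP 2 has at most one smooth solution $q$.}

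\medskip
\textbf{Theorem 4.5.} \emph{Let $g$ satisfy (G1) and (G3), and let $T=\infty$. Let $\tilde g$ be any smooth metric which equals $g$ outside of $\Omega$ and produces the same data (2.3) in CIP 3. Then $g=\iota^*\tilde g$ for a diffeomorphism $\iota$ of $\R^n$ which is the identity outside of $\Omega$.}

\medskip
\textbf{Remarks 4.1}:
\begin{enumerate}
\item \emph{Let $y_1,\dots,y_{n+1}$ be the vertices of a simplex which contains $\Om$ in its interior. Then (G1), with $F=|x|^2$, and (G2) hold for $c=1$. They persist under $C^2$-small perturbations of $c$ in $\Omega$. Thus $n+1$ sources distinguish each such speed from all other speeds, and they determine an arbitrarily large potential.}
\item \emph{Closeness to a constant is not needed. Suppose that every geodesic starting in $\Om$ leaves $\Om$ before it reaches its cut point. Then each unit vector at a point $x\in\Om$ is the direction of a ray from an exterior point of which $x$ is not a cut point. By compactness, finitely many sources satisfy (G2) and the density condition in (G3). Also, (G2) and (G3) allow each individual wave to have caustics in $\Omega$.}
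\item \emph{If $\R^n\setminus\Om$ is connected and $T=\infty$, then by Lemma 2.2 the receivers may be confined to any nonempty open subset of it.}
\item \emph{Our proof needs sources on all sides. It does not settle the case of a single source. We do not address stability or numerical reconstruction.}
\end{enumerate}

\section{Proofs}

\subsection{Proof of Lemma 4.1}

We start with a standard identity, which is also used in the next subsection. Let $\mathbf g=\langle\cdot,\cdot\rangle$ be a Riemannian or Lorentzian metric. In (5.1)--(5.3) the Laplacian $\Box$, the gradient and the Hessian refer to $\mathbf g$. For smooth functions $\varphi,Z$ denote
\[
v=e^{\lambda\varphi}Z,\qquad m=\Box\varphi-2\kappa,
\]
\[
S_1=\Box v+\lambda^2\langle\nabla\varphi,\nabla\varphi\rangle v,\qquad S_2=-2\lambda\langle\nabla\varphi,\nabla v\rangle-\lambda mv .
\]
Then $S_1+S_2=e^{\lambda\varphi}\Box Z+2\kappa\lambda v$. Hence
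\begin{equation}
\tfrac12\big(e^{\lambda\varphi}\Box Z\big)^2\ge S_1S_2-2\kappa^2\lambda^2v^2. \tag{5.1}
\end{equation}
The product rule gives
\begin{multline}
S_1S_2=\lambda\operatorname{div}U+2\lambda(\nabla^2\varphi-\kappa\mathbf g)(\nabla v,\nabla v)\\
+2\lambda^3(\nabla^2\varphi+\kappa\mathbf g)(\nabla\varphi,\nabla\varphi)v^2+\lambda v\langle\nabla m,\nabla v\rangle, \tag{5.2}
\end{multline}
\begin{equation}
U=-2\langle\nabla\varphi,\nabla v\rangle\nabla v+\big(\langle\nabla v,\nabla v\rangle-\lambda^2\langle\nabla\varphi,\nabla\varphi\rangle v^2\big)\nabla\varphi-mv\nabla v. \tag{5.3}
\end{equation}

To prove (4.1), let $v=e^{\lambda\psi}f$. Then $e^{\lambda\psi}Xf=Xv-\lambda(X_0\psi)v$, and $X_0\psi$ is bounded away from zero in $D_{2r}$. Multiply by $v$ and integrate. Since $|\int vXv\,dx|\le C\int v^2dx$, we obtain (4.1) for $i=0$. For $i>0$ apply this estimate to the derivatives of $f$ and absorb the commutators.

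Estimate (4.2) is the usual $H^2$ estimate for $g^{kl}\partial_k\partial_l v$.

Next, take $\mathbf g=g$ and $\varphi=\psi$ in (5.1), (5.2). The second and third terms on the right of (5.2) are positive definite near $p$. Integrating, and absorbing lower order terms, we obtain $\lambda^{1/2}|f|_1\le C|\A f|_0$. Applied to $\partial_kf$ and $\lambda f$, this gives $\lambda^{1/2}|f|_2\le C|\A f|_1$. In the same way (4.2) gives $|f|_3\le C(|\A f|_1+\lambda|f|_2)$. These two estimates imply (4.3). $\square$

\subsection{Proof of Theorem 4.1}

First consider one wave and omit the index $j$. Take $\mathbf g=g-dt^2$, where $t=s+\tau(x)$, and take $\varphi$ from (3.9). Then $P-\Box$ is a first order operator. In the coordinates $(x,s)$ the volume element is $dV_g\,ds$, and
\begin{equation}
\langle dw,dw'\rangle=g^{kl}\partial_kw\,\partial_lw'-w_sLw'-w'_sLw. \tag{5.4}
\end{equation}

At the point $(p,0)$ and for $\sigma=0$, the $\mathbf g$-Hessian of $\varphi$ equals $\nabla^2\psi-2\beta\,ds^2$. Since $ds^2\le2(g+dt^2)$, we have there
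\[
\nabla^2\psi-2\beta\,ds^2-\kappa\mathbf g\ge(\kappa-4\beta)(g+dt^2).
\]
At the same point the coefficient of $2\lambda^3v^2$ in (5.2) is at least $(3\kappa-2\beta)|\nabla\psi|^2>0$. By continuity, both quantities are uniformly positive in $Q_{2r}$ if $r$ and $\sigma$ are small.

Let $Z\in C_0^\infty(Q_{2r})$. The integral of $\operatorname{div}U$ over $Q_{2r}$ equals $-\int_{s=0}ds(U)\,dV_g$. We compute $ds(U)$ at $s=0$, using (5.3), (5.4) and $\varphi_s=\sigma$. The terms with $v_s$ cancel, and we obtain
\[
ds(U)=g\big(L,\mathcal T(v)\big)-2\sigma\big[(Lv)^2+\lambda^2(L\psi)^2v^2\big]+mvLv,
\]
\begin{equation}
\mathcal T(v)=2g(\nabla\psi,\nabla v)\nabla v-\big(|\nabla v|^2-\lambda^2|\nabla\psi|^2v^2\big)\nabla\psi. \tag{5.5}
\end{equation}
From now on $\nabla$ is again the $g$-gradient in $x$. Observe that (5.5) does not involve $\tau$. By (5.1) and (5.2), for large $\lambda$
\begin{equation}
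c_0\lambda\big(\|Z\|_1^2+\|Z_s\|_0^2\big)+I(v)\le C\|PZ\|_0^2, \tag{5.6}
\end{equation}
\[
I(v)=\lambda\int_{s=0}\Big\{2\sigma\big[(Lv)^2+\lambda^2(L\psi)^2v^2\big]-g\big(L,\mathcal T(v)\big)-mvLv\Big\}dV_g .
\]

Apply (5.6) to $\sqrt{\mu_j}Z_j$, where $Z_j=M_jY_j$, and denote $v_j=e^{\lambda\varphi}\sqrt{\mu_j}Z_j$. Since $\A Y_j=2\partial_sZ_j+P_jY_j$, estimates (4.2) and (4.1) imply
\begin{equation}
\|Y_j\|_2\le C\big(\|Z_j\|_1+\|\partial_sZ_j\|_0+\lambda^{-1}\|M_jP_jY_j\|_0\big). \tag{5.7}
\end{equation}
Also, $P_jZ_j=M_jP_jY_j+[\A,M_j]Y_j$. By (5.7), for large $\lambda$ the left side of (5.6) absorbs this commutator, as well as the terms with derivatives of $\mu_j$. Thus
\begin{equation}
c_0\lambda\sum_j\|Y_j\|_2^2+\sum_jI_j(v_j)\le C\sum_j\|M_jP_jY_j\|_0^2. \tag{5.8}
\end{equation}

It remains to estimate the sum of the front terms. Denote
\[
w=e^{\lambda\psi}h,\qquad e_j=Z_j(\cdot,0)-a_j\cdot h,\qquad \rho=|h|_1,\qquad \varepsilon=\lambda^{-1}\rho+\sum_j|e_j|_1 .
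\]
The number $\rho$ is comparable to $\|\nabla w\|_{L^2}+\lambda\|w\|_{L^2}$. At $s=0$ we have
\begin{equation}
(\nabla v_j,\lambda v_j)=\sqrt{\mu_j}\,\big(a_j\cdot\nabla w,\ \lambda a_j\cdot w\big)+r_j,\qquad \|r_j\|_{L^2}\le C\varepsilon . \tag{5.9}
\end{equation}
The expression $g(L_j,\mathcal T(v_j))$ is linear in $L_j$ and quadratic in $(\nabla v_j,\lambda v_j)$, and its coefficients are bounded and independent of $j$. By (4.5) and polarization, the main terms of (5.9) make no contribution to its sum over $j$. Hence
\begin{equation}
\Big|\sum_j\int_{s=0}g\big(L_j,\mathcal T(v_j)\big)dV_g\Big|\le C(\rho\varepsilon+\varepsilon^2). \tag{5.10}
\end{equation}

Next, (4.6) and Plancherel's theorem give
\[
\sum_j\int\mu_j(a_j\cdot L_jw)^2dV_g\ge c_0\|\nabla w\|_{L^2}^2
\]
when the coefficients are frozen at $p$. The same is then true for the variable coefficients if $r$ is small. Condition (4.6) with $\xi=d\psi(p)$ gives $\sum_j\mu_j(L_j\psi)^2(a_j\cdot w)^2\ge c_0|w|^2$ in $D_{2r}$. Therefore, by (5.9),
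\begin{equation}
\sum_j\int_{s=0}\big[(L_jv_j)^2+\lambda^2(L_j\psi)^2v_j^2\big]dV_g\ge c_0\rho^2-C\varepsilon^2. \tag{5.11}
\end{equation}
Finally, the integrals of $m_jv_jL_jv_j$ are bounded by $C\lambda^{-1}(\rho+\varepsilon)^2$. Since $\lambda\sigma=B\lambda^{1/2}$ and $\sigma\le1$, estimates (5.10) and (5.11) yield
\[
\sum_jI_j(v_j)\ge c_0B\lambda^{1/2}\rho^2-C\lambda(\rho\varepsilon+\varepsilon^2)-C\rho^2 .
\]
Apply Young's inequality to $\lambda\rho\varepsilon$ and use $\lambda\le B^{-1}\lambda^{3/2}$. For large $\lambda$ we obtain
\[
\sum_jI_j(v_j)\ge c_0B\lambda^{1/2}\rho^2-CB^{-1}\lambda^{3/2}\sum_j|e_j|_1^2 .
\]
Together with (5.8), this proves (4.7). $\square$

\subsection{Proof of Theorem 4.2}

By (4.4), $dF(p)\neq0$. In cases (a) and (c) let $\mathcal S$ be the space of scalar matrices and of all symmetric matrices respectively, and define $a_j\cdot z=\frac14\tilde V_j(\cdot,0)z(d\tau_j,d\tau_j)$. In case (b) let $\mathcal S=\R$ and $a_j=-\frac12\tilde V_j(\cdot,0)$.

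We verify (4.5) and (4.6). Suppose that $0$ is interior to the convex hull of the values at $p$ of finitely many smooth vector functions. Then these values span the whole space, and a positive combination of all of them vanishes. Correcting the coefficients of a basis, we obtain smooth positive coefficients for which the combination vanishes near $p$.

In cases (a) and (b) apply this to $L_j$. Since the $a_j$ are nonvanishing scalars, (4.5) and (4.6) follow. In case (c) apply it to $d\tau_j^{\otimes5}$, which gives (4.5). If (4.6) failed, then the nonzero quintic form
\[
\eta\mapsto g^{-1}(\xi,\eta)\,z(\eta,\eta)\,g^{-1}(\eta,\eta)
\]
would vanish at all $d\tau_j(p)$. This is impossible, because their fifth powers span $\mathrm{Sym}^5$.

Consider cases (a) and (c). By continuity, $L_j'(p)=L_j(p)$. Fix $r$ so small that Theorem 4.1 holds and that Lemma 4.1 applies to all $M_j$ and $L'_j$. Take $\chi\in C_0^\infty(D_{2r})$ equal to $1$ in $D_r$, and $\chi_0\in C_0^\infty([0,2r))$ equal to $1$ on $[0,r]$. Replace $H,\theta_j,W_j$ with $\chi H,\chi\theta_j,\chi\chi_0W_j$, and redefine $h=\A H$, $Y_j=M_jW_j$ accordingly. The coefficients of all operators are left unchanged.

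Equations (3.4), (3.6), (3.7) now hold up to smooth errors which do not depend on $\lambda$. These errors are supported where $F\le F(p)$ and either $|x-p|\ge r$ or $s\ge r$. On that set $\varphi\le-\beta r^2+2r\sigma$. Hence, for large $\lambda$, all their weighted norms are at most $e^{-\delta\lambda}$, even after multiplication by any fixed power of $\lambda$. Here $\delta=\beta r^2/2$.

Let $\rho=|h|_1$. By (4.3), (4.1) and (3.4),
\begin{equation}
|H|_2\le C\lambda^{-1/2}\rho,\qquad |\theta_j|_3\le C\lambda^{-1}|H|_3+e^{-\delta\lambda}\le C\lambda^{-1/2}\rho+e^{-\delta\lambda}. \tag{5.12}
\end{equation}
By (4.1), $\|W_j\|_2\le C\lambda^{-1}\|Y_j\|_2$. Thus (3.6), (3.7), (3.10) and (5.12) imply
\[
\|M_jP_jY_j\|_0^2\le C\|Y_j\|_2^2+C_B\lambda^{-1/2}\rho^2+e^{-\delta\lambda},
\]
\[
\lambda^{3/2}\big|M_jY_j(\cdot,0)-a_j\cdot h\big|_1^2\le C\lambda^{1/2}\rho^2+e^{-\delta\lambda}.
\]
Substituting in (4.7), we obtain
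\begin{multline}
B\lambda^{1/2}\rho^2+\lambda\sum_j\|Y_j\|_2^2\\
\le C\sum_j\|Y_j\|_2^2+\big(CB^{-1}\lambda^{1/2}+C_B\lambda^{-1/2}\big)\rho^2+Ce^{-\delta\lambda}. \tag{5.13}
\end{multline}
Since $C$ does not depend on $B$, we can fix $B$ with $B^2>2C$. Then (5.13) and (5.12) give $|H|_0^2\le Ce^{-\delta\lambda}$ for large $\lambda$. Letting $\lambda\to\infty$, we see that $H=0$ in $\{2\psi>-\delta\}\cap D_r$. This set is a neighborhood of $p$.

In case (b), take $h=\chi(q-\tilde q)$ and $Y_j=\chi\chi_0\partial_sW_j$. Then (3.8), (3.10) and (4.7) give (5.13) directly, and so $h=0$ near $p$. $\square$

\subsection{Proofs of Theorems 4.3 and 4.4}

The first lemma provides a point at which no ray is tangent to the level surface of $F$.

\medskip
\textbf{Lemma 5.1.} \emph{Let (G1) and (G2) hold, and let $K\subset\Om$ be compact and nonempty. Then $F$ in (G1) can be chosen so that its maximum over $K$ is attained at a point $p$ with the following property. There is a set $J\subset J(p)$ for which (4.4) holds and $0$ is interior to the convex hull of $\{L_j(p):j\in J\}$.}

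\textbf{Proof.} Let $p$ be a maximum point, and let $J=J(p)$. Subtracting a small multiple of $|x-p|^2$, we make $p$ the only maximum point without changing $dF(p)$. After a $C^2$-small perturbation of $F$, all maximum points are then close to $p$. Hence such a perturbation preserves (G1), the inclusion $J\subset J(p)$, the convex hull property, and those inequalities (4.4) which already hold. By induction, it suffices to remove one equality $L_jF(p)=0$ by an arbitrarily small perturbation.

Let $\Phi_t$ be the flow of a compactly supported vector field which equals $L_j$ near $p$. The function $\Theta(t)=\max_KF\circ\Phi_t$ is Lipschitz. For small $t$ the curve $\Phi_t(p)$ is a geodesic. Hence (G1) and $L_jF(p)=0$ imply $\Theta(t)\ge F(\Phi_t(p))>\Theta(0)$ for small $t>0$. Therefore there are arbitrarily small $t$ for which $\Theta'(t)$ exists and is nonzero. Let $p_t$ be a maximum point of $F\circ\Phi_t$ on $K$. The function $t'\mapsto F(\Phi_{t'}(p_t))$ touches $\Theta$ from below at $t$. Thus $L_j(F\circ\Phi_t)(p_t)=\Theta'(t)\ne0$, and $F\circ\Phi_t$ is the required perturbation. $\square$

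\medskip
The second lemma explains why no condition on the second medium is needed.

\medskip
\textbf{Lemma 5.2.} \emph{Let $p\in\Om$ and $\nabla^2F(p)>0$. Let $G$ be the part of a small neighborhood of $p$ in which $F>F(p)$. Let $\iota$ be a diffeomorphism of this neighborhood onto an open subset of $\R^n$. Suppose that for some $j$ and some $T'>\tau_j(p)$}
\[
\iota^*\tilde g=g\ \text{ in }G,\qquad \tilde E_j(\iota(x),t)=E_j(x,t)\ \text{ in }G\times(-\infty,T').
\]
\emph{Then $\tilde\tau_j\circ\iota=\tau_j$ in $\overline G$ near $p$. In particular, $\iota(p)\neq y_j$. If $j\in J(p)$, then $\iota(p)$ is not a cut point of $y_j$ for $\tilde g$.}

\textbf{Proof.} We identify points via $\iota$ and omit $j$. By Lemma 2.1, $\tau(x)$ is the least $t$ for which $(x,t)$ belongs to the singular support of $E$. The same holds for $\tilde\tau$ and $\tilde E$. This proves the first claim.

Let $p$ not be a cut point for $g$, and denote $t_0=\tau(p)$. Let $\gamma$ be a unit speed $\tilde g$-geodesic from $y$ such that $(\gamma(t),t)$ is close to $(p,t_0)$ and $\gamma(t)\in G$. Since $WF(\tilde E)=WF(E)$ at this point, Lemma 2.1 implies
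\begin{equation}
\dot\gamma(t)=L(\gamma(t)). \tag{5.14}
\end{equation}
Now let $\gamma$ be a minimizing $\tilde g$-geodesic from $y$ to $p$. Its length is $t_0$. The two metrics agree to first order at $p$, and so $(F\circ\gamma)''(t_0)>0$. Hence $\gamma(t)\in G$ for all $t$ in an open interval $I$ with the endpoint $t_0$. By (5.14), $\dot\gamma(t_0)=L(p)$. Thus $\gamma$ is unique.

For each $t\in I$, (5.14) also holds for all geodesics from $y$ close to $\gamma$. Differentiating, we see that every normal Jacobi field $\zeta$ along $\gamma$ with $\zeta(0)=0$ satisfies $\zeta'=\nabla_\zeta L$ on $I$. By continuity, this holds at $t_0$. If $\zeta(t_0)=0$, then $\zeta'(t_0)=0$, and so $\zeta\equiv0$. Thus $p$ is not conjugate to $y$ along the unique minimizer, that is, $p$ is not a cut point. $\square$

\medskip
Suppose now that $c\ne\tilde c$ in Theorem 4.3, or $q\neq\tilde q$ in Theorem 4.4. Let $K\subset\Om$ be the support of the difference, and take $F,p,J$ from Lemma 5.1.

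Let $x\in\Om$ and $F(x)>F(p)$. Consider a geodesic from $x$ with $(F\circ\gamma)'(0)\ge0$. The function $F$ increases along it while it stays in $\Om$. Hence it avoids $K$ until it leaves $\Om$, which happens after a length of at most $\ell$. Apply Lemma 2.2 with $D=\R^n\setminus K$ and $D_0=\R^n\setminus\Om$. We obtain $E_j=\tilde E_j$ in $G\times(-\infty,T-\ell)$, where $G$ is as in Lemma 5.2. By (4.8), $T-\ell>\tau_j(p)$.

By Lemma 5.2 with $\iota=\mathrm{id}$ and by Lemma 2.1, for $j\in J$ both waves have the form (2.4) near $(p,\tau_j(p))$, and $\tau_j=\tilde\tau_j$ in $G$. The convolution in Lemma 2.1 involves only earlier times. Hence $V_j=\tilde V_j$ for $x\in G$ and small $s$. Case (a) or case (b) of Theorem 4.2 now shows that the coefficients coincide near $p$. This contradicts $p\in K$. $\square$

\subsection{Proof of Theorem 4.5}

By (G1) and (G3), $F<0$ in $\Omega$ and $dF\ne0$ on $\partial\Omega$. For $a\le0$ let
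\[
U_a=\R^n\setminus\{x\in\Om:F(x)\le a\}.
\]
Call a smooth map $\iota:U_a\to\R^n$ \emph{admissible} if it is the identity outside of $\Om$, $\iota^*\tilde g=g$, and $\tilde E_j(\iota(x),t)=E_j(x,t)$ for all $j$. By Lemma 2.2, the identity is admissible on $U_0$. As in the previous subsection, every point of $U_a$ is joined to $U_0$ within $U_a$. A local isometry of a connected set is determined by its germ at one point. Hence the admissible map on $U_a$ is unique if it exists.

Let $a$ be the infimum of the values for which it exists, and suppose that $a>-\infty$. Then an admissible map $\iota$ exists on $U_a$. Let $p\in\Om$ and $F(p)=a$, and let $G$ be as in Lemma 5.2. We extend $\iota$ to a neighborhood of $p$ in three steps.

\emph{Step 1: a smooth extension.} Take a point $x_*\in G$ close to $p$. If $dF(p)\ne0$, take it on the geodesic from $p$ in the direction $\nabla F(p)$. Define
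\[
\iota_1=\widetilde{\exp}_{\iota(x_*)}\circ d\iota(x_*)\circ\exp_{x_*}^{-1}.
\]
This map is smooth near $p$. It equals $\iota$ at each point $x$ whose geodesic segment to $x_*$ lies in $G$. If $dF(p)\neq0$, this is true for all $x\in G$ near $p$, since $F$ increases along the segment. If $dF(p)=0$, then $G$ is a punctured neighborhood of $p$, and it is true for a dense set of $x$. In both cases $\iota_1=\iota$ in $G$ near $p$, and $d\iota_1(p)$ is an isometry by continuity. By Lemma 5.2, $\iota_1(p)\ne y_j$ for all $j$. If $dF(p)=0$, then $\iota_1$ is already an isometry near $p$, and we skip Step 2.

\emph{Step 2: an isometric extension.} By the spectral theorem, $E_j$ grows at most polynomially in $t$. For $\omega>0$ the Laplace transform $\hat E_j(x,\omega)=\int e^{-\omega t}E_j\,dt$ is smooth near $p$ and satisfies $\Delta_g\hat E_j=\omega^2\hat E_j$ there.

The differentials $d\hat E_j(p,\omega)$, for all $j$ and $\omega$, span $T_p^*\R^n$. Otherwise a vector $\xi\ne0$ would annihilate them all. Then $\partial_\xi E_j(p,\cdot)=0$, by the uniqueness of the Laplace transform. Near $t=\tau_j(p)$, however, (2.4) shows that for $j\in J(p)$
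\[
\partial_\xi u_j(p,t)=-\partial_\xi\tau_j(p)\,V_j(p,0)\,\delta(t-\tau_j(p))+\text{a bounded function}.
\]
Hence $\partial_\xi\tau_j(p)=0$ for all $j\in J(p)$, which contradicts (G3).

Thus $n$ of these functions, $z^i=\hat E_{j_i}(\cdot,\omega_i)$, are coordinates near $p$. Let $\tilde z^i$ be the corresponding functions for $\tilde g$, composed with $\iota_1$. They equal $z^i$ in $G$, and so they are coordinates near $p$ as well. The map $\iota_2=\iota_1\circ\tilde z^{-1}\circ z$ still equals $\iota$ in $G$. In the coordinates $z$, the Laplace--Beltrami operators of $g$ and $\iota_2^*\tilde g$ have the same first order part $\sum_i\omega_i^2z^i\partial_{z^i}$.

Choose an orthonormal frame at $p$ whose last vector is parallel to $\nabla F(p)$. By (G3) and the choice of $\delta_n$, there is a set $J\subset J(p)$ which satisfies (4.4) and the convex hull condition in case (c) of Theorem 4.2. The other hypotheses of that theorem follow from Lemmas 5.2 and 2.1. Hence $\iota_2^*\tilde g=g$ near $p$.

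\emph{Step 3: the waves.} Let $\iota_p$ be the isometric extension just obtained. For every $j$, the difference $\tilde E_j(\iota_p(x),t)-E_j(x,t)$ solves the homogeneous wave equation for $x$ in a ball around $p$. It vanishes for $x\in G$. By Lemma 2.2 it vanishes for all $x$ in this ball.

By compactness, there is $\epsilon>0$ such that $\iota$ extends in this way to the ball of radius $3\epsilon$ around each point of $\{x\in\Om:F(x)=a\}$. If two of the concentric balls of radius $\epsilon$ intersect, then one of them lies in the triple of the other and meets $U_a$. Hence the two extensions agree on it. We obtain an admissible map on $U_{a'}$ for some $a'<a$, which is a contradiction.

Therefore an admissible map exists on all of $\R^n$. It is a local isometry of complete manifolds, and hence a covering of $\R^n$. Since $\R^n$ is simply connected, it is a diffeomorphism. $\square$

\begin{thebibliography}{99}

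\bibitem{BK} M.~I. Belishev and Y.~V. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), \emph{Comm. Partial Differential Equations} 17 (1992), 767--804.

\bibitem{BY} M. Bellassoued and M. Yamamoto, \emph{Carleman Estimates and Applications to Inverse Problems for Hyperbolic Systems}, Springer, 2017.

\bibitem{BuK} A.~L. Bukhgeim and M.~V. Klibanov, Uniqueness in the large of a class of multidimensional inverse problems, \emph{Soviet Math. Dokl.} 24 (1981), 244--247.

\bibitem{HLO} T. Helin, M. Lassas and L. Oksanen, An inverse problem for the wave equation with one measurement and the pseudorandom source, \emph{Anal. PDE} 5 (2012), 887--912.

\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators}, vols. III and IV, Springer, 1985.

\bibitem{KKL} A. Katchalov, Y. Kurylev and M. Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.

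\bibitem{KLNY} M.~V. Klibanov, J. Li, L.~H. Nguyen and Z. Yang, Convexification numerical method for a coefficient inverse problem for the radiative transport equation, arXiv:2206.11675.

\bibitem{KLZ} M.~V. Klibanov, J. Li and W. Zhang, Convexification for the inversion of a time dependent wave front in a heterogeneous medium, \emph{SIAM J. Appl. Math.} 79 (2019), 1722--1747.

\bibitem{LTU} M. Lassas, M. Taylor and G. Uhlmann, The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary, \emph{Comm. Anal. Geom.} 11 (2003), 207--221.

\bibitem{MPS} S. Ma, L. Potenciano-Machado and M. Salo, Fixed angle inverse scattering for sound speeds close to constant, \emph{SIAM J. Math. Anal.} 55 (2023).

\bibitem{MS} S. Ma and M. Salo, Fixed angle inverse scattering in the presence of a Riemannian metric, \emph{J. Inverse Ill-Posed Probl.} 30 (2022).

\bibitem{ORS1} L. Oksanen, Rakesh and M. Salo, Rigidity in fixed angle inverse scattering for Riemannian metrics, preprint, 2024.

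\bibitem{ORS2} L. Oksanen, Rakesh and M. Salo, Fixed angle inverse scattering with non-constant velocity, preprint, 2025.

\bibitem{RS1} Rakesh and M. Salo, The fixed angle scattering problem and wave equation inverse problems with two measurements, \emph{Inverse Problems} 36 (2020), 035005.

\bibitem{RS2} Rakesh and M. Salo, Fixed angle inverse scattering for almost symmetric or controlled perturbations, \emph{SIAM J. Math. Anal.} 52 (2020), 5467--5499.

\bibitem{Rom} V.~G. Romanov, \emph{Investigation Methods for Inverse Problems}, VSP, 2002.

\bibitem{St} P. Stefanov, Local and global lens rigidity and tensor tomography on Riemannian surfaces, arXiv:2612.40316.

\bibitem{SU} P. Stefanov and G. Uhlmann, Recovery of a source term or a speed with one measurement and applications, \emph{Trans. Amer. Math. Soc.} 365 (2013), 5737--5758.

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge, \emph{Ann. of Math.} 194 (2021), 1--95.

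\bibitem{T} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, \emph{Comm. Partial Differential Equations} 20 (1995), 855--884.

\end{thebibliography}
\end{document}
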